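\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Boundary regularity and rationality]{The boundary regularity needed for
rationality of proper holomorphic maps between bounded symmetric domains of the
first kind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p>q$ and let $f:D_{p,q}\to D_{p',q'}$ be a holomorphic map that sends an open
piece of the Shilov boundary into the Shilov boundary. We prove that $f$ is rational
if it is $C^\alpha$ there with $\alpha>k/2$ and $p'-q'<\binom{p-q+k}{k}$. Conversely,
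we construct non-rational proper maps of this kind, of class $C^k$ on the closed
domain, with $p'-q'=O(k^{p-q}\log k)$. This determines the regularity needed for
rationality up to a logarithmic factor. Both results are new for balls, where they
improve Forstneri\v c's theorem and show that no finite regularity implies rationality
in all codimensions. They also correct a theorem stated by S.-Y.~Kim.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how smooth a proper holomorphic map between bounded symmetric domains
of type one must be at the boundary in order to be rational. For $p\ge q\ge1$ let
$M(p,q)$ be the space of complex $p\times q$ matrices, and write
\[
D_{p,q}=\{Z\in M(p,q):Z^*Z<I\},\qquad S_{p,q}=\{Z\in M(p,q):Z^*Z=I\}
\]
for the domain and its Shilov boundary. Thus $D_{n,1}$ is the unit ball $\B^n$.

For balls, L{\o}w \cite{L85}, Forstneri\v c \cite{F86} and Dor \cite{Do90} constructed
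non-rational proper maps that are continuous up to the boundary. In the other direction
there is the following theorem of Forstneri\v c \cite{F89}, whose last assertion is due
to Cima and Suffridge \cite{CS90}.

\begin{Thm}\label{Fo}
Let $N>n>1$ and let $U$ be a ball centered on $\partial\B^n$. Suppose
$f:\overline{\B^n}\cap U\to\C^N$ is of class $C^{N-n+1}$, is holomorphic on
$\B^n\cap U$, and maps $\partial\B^n\cap U$ into $\partial\B^N$. Then $f$ is rational,
of degree bounded in terms of $n$ and $N$. Its reduced denominator has no zero on
$\overline{\B^n}$.
\end{Thm}

Less regularity is known to suffice in small codimension: $C^2$ if $N<2n-1$, by Huang
\cite{H99}, and $C^3$ if $N\le n(n+1)/2$, by Huang, Ji and Xu \cite{HJX05}. H\"older
exponents above $1/2$ suffice for maps with a large symmetry group \cite{HP26}. In
general, $C^{N-n+1}$ is still the hypothesis in use (see \cite{HYY26}), and its
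optimality was left open in \cite{Mi03}. It is a well-known question whether some
regularity independent of the codimension is enough.

In higher rank, rigidity under restrictions on the ranks or dimensions was proved by
Tsai \cite{Ts93}, Kim and Zaitsev \cite{KZ15}, Kim, Mok and Seo \cite{KMS23} and Gao
\cite{G26}, among others. Without such restrictions, Kim \cite[Theorem 1.2]{K23}
considers a proper map $f:D_{p,q}\to D_{p',q'}$, $q,q'\ge2$, that is $C^2$ near a point
of $S_{p,q}$ and there maps $S_{p,q}$ into $S_{p',q'}$. Two conclusions are stated.
\begin{enumerate}
\item[(a)] $f=\imath\circ(F_1\times F_2)$, where $\imath$ is a holomorphic totally
geodesic isometric embedding of a product $\Omega_1'\times\Omega_2'$ of bounded
symmetric domains, $F_1$ is proper and rational, and $F_2$ is not proper.
\item[(b)] If $p>q$, then $f$ is rational.
\end{enumerate}
We shall see that neither conclusion holds in this generality. Our first result is a
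rationality theorem that does hold. It needs neither properness nor a condition on the
ranks.

\begin{Thm}\label{main}
Let $p>q\ge1$, $p'\ge q'\ge1$ and $k\ge1$ be integers with
\[
p'-q'<\binom{p-q+k}{k}.
\]
Let $f:D_{p,q}\to D_{p',q'}$ be holomorphic. Suppose that, for some neighborhood $U$ of
a point of $S_{p,q}$ and some $\alpha>k/2$, the map $f$ extends to
$\overline{D_{p,q}}\cap U$ in the H\"older class $C^\alpha$ and sends $S_{p,q}\cap U$
into $S_{p',q'}$. Then $f$ is rational.
\end{Thm}

Taking $k=3$ gives (b) for $p'-q'<\binom{p-q+3}{3}$, with $C^2$ lowered to
$C^{3/2+\varepsilon}$. For maps $\B^n\to\B^N$ the condition reads
$N\le\binom{n+k-1}{k}$. So the exponent $N-n+1$ in Theorem \ref{Fo} can always be
replaced by one of order $N^{1/(n-1)}$, and $C^{1+\varepsilon}$ suffices in the ranges
of \cite{H99} and \cite{HJX05}.

Our second result shows that Theorem \ref{main} is nearly optimal.

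\begin{Thm}\label{sharp}
For $p>q\ge1$ there is a constant $C$ with the following property. If $k\ge2$ and
$N\ge Ck^{p-q}\log k$, then there is a non-rational holomorphic map
$\Psi:D_{p,q}\to\B^N$, of class $C^k$ on $\overline{D_{p,q}}$, with $|\Psi|=1$ on
$S_{p,q}$. Consequently
\[
f(Z)=\begin{pmatrix}Z&0\\0&\Psi(Z)\end{pmatrix}
\]
is a non-rational proper map $D_{p,q}\to D_{p+N,q+1}$ that is $C^k$ on the closure and
sends Shilov boundary to Shilov boundary.
\end{Thm}

Thus (b) fails for every $p>q\ge2$, with any finite regularity in place of $C^2$. When
$q=1$, the map $\Psi$ is itself a non-rational proper $C^k$ map between balls. This
answers the question above in the negative.

\begin{Cor}\label{cor}
Fix $p>q\ge1$. Let $\kappa(c)$ be the least integer $k\ge1$ such that every proper
holomorphic map $D_{p,q}\to D_{p',q'}$ with $p'-q'\le c$, which is $C^k$ on the closure
and sends $S_{p,q}$ into $S_{p',q'}$, is rational. Then for large $c$
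\[
C^{-1}(c/\log c)^{1/(p-q)}\le\kappa(c)\le C\,c^{1/(p-q)},\qquad C=C(p,q).
\]
If $q=1$, the same bounds hold when only balls are allowed as targets.
\end{Cor}

We do not know whether the logarithm can be removed. For $p=q$, even analyticity yields
neither rationality nor (a).

\begin{Pro}\label{tube}
For $q\ge2$ there is a non-rational proper map $f:D_{q,q}\to D_{q^2+1,q^2}$,
holomorphic near $\overline{D_{q,q}}$ and sending Shilov boundary to Shilov boundary,
that is not of the form \textup{(a)}.
\end{Pro}

The proof of Theorem \ref{main} starts, as in \cite{F89,La01}, from the tangential
derivatives of the map. The usual argument differentiates until their span stops
growing. We use only the \emph{first} linear relation among them. Together with the
equation of the target, this relation raises the H\"older exponent by a fixed amount,
and the gain can be iterated until Theorem \ref{Fo} applies. The anisotropic estimates
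involved are of the kind introduced by Stein \cite{S73}.

For Theorem \ref{sharp} we add terms of increasing frequency, each almost orthogonal to
the sum of its predecessors. This idea goes back to Nash \cite{N54} and, for
holomorphic maps, to \cite{L85,F86,Do90}. What is new is that orthogonality is imposed
to high order, using only $O(k^{p-q}\log k)$ coordinates.

Section 2 fixes notation. Section 3 treats maps defined on a piece of a sphere, and
Section 4 contains the construction. The results stated above are proved in Section 5.

\section{Preliminaries}

\subsection{The Siegel realization}
Let $d=p-q\ge1$. Split $Z\in M(p,q)$ into an upper block $Z_1\in M(q,q)$ and a lower
block $Z_2\in M(d,q)$, and put $\Delta(Z)=\det(I-Z_1)$. The Cayley transform
\[
Y=Z_2(I-Z_1)^{-1},\qquad W=i(I+Z_1)(I-Z_1)^{-1}
\]
is birational, is biholomorphic on $\{\Delta\ne0\}$, and satisfies
\begin{equation}\label{cayley}
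\Im W-Y^*Y=(I-Z_1^*)^{-1}(I-Z^*Z)(I-Z_1)^{-1}.
\end{equation}
Here $\Re$ and $\Im$ of a square matrix are its Hermitian real and imaginary parts.
The transform maps $D_{p,q}$ onto $\{\Im W>Y^*Y\}$, and the dense subset
$S_{p,q}\cap\{\Delta\neq0\}$ of $S_{p,q}$ onto $\{\Im W=Y^*Y\}$.

\subsection{The Heisenberg group}
Inner products are linear in the first variable, and $z\cdot\zeta=\sum z_j\zeta_j$. For
$x=(z,w)$ and $y=(z',w')$ in $\C^d\times\C$ put
\[
\zeta=\overline{z'},\qquad
\rho(x,y)=\frac{w-\overline{w'}}{2i}-z\cdot\zeta,\qquad \rho(x)=\rho(x,x).
\]
Let $\U_R=\{\rho>-R\}$. Then $\U=\U_0$ is the Siegel realization of $\B^{d+1}$. Its
boundary $\HH$ has coordinates $(z,t)$, $t=\Re w$. A point $a=(z_0,w_0)\in\HH$ acts on
$\C^{d+1}$ by
\[
ax=(z+z_0,\;w+w_0+2i\,z\cdot\bar z_0).
\]
This action preserves $\rho(x,y)$ and makes $\HH$ a group with bi-invariant measure
$da=dz\,dt$. Every point $x$ has the form $a(0,i\rho(x))$.

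We also use
\[
\delta_r(z,w)=(rz,r^2w),\qquad \|x\|=|z|^2+|w|,\qquad \omega(x)=1+\|x\|.
\]
Directly from the definitions, for $a\in\HH$ and real $h$,
\begin{equation}\label{omega}
\omega(ax)\le5\omega(a)\omega(x),\quad \omega(a)\le5\omega(ax)\omega(x),\quad
4\omega(a(0,ih))\ge\omega(a)+|h|.
\end{equation}
Hence $\int_\HH\omega(a^{-1}x)^{-d-2}da$ is bounded in $x$ and tends to $0$ as
$\rho(x)\to\infty$.

\subsection{Separately rational functions}
Call a continuous function $\varphi$ on a connected open subset of $\mathbb R^n$
\emph{rational} if $A\varphi=B$ for polynomials $A\ne0$ and $B$. This is a local
property. The next lemma is classical (cf.\ \cite{P78}).

\begin{Lem}\label{sep}
Let $\varphi(\tau,y)$ be continuous on the product of an interval and a box. If every
$\varphi(\tau,\cdot)$ is rational and every $\varphi(\cdot,y)$ is rational of degree
at most $D$, then $\varphi$ is rational.
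\end{Lem}

\begin{proof}
Among the functions $\tau^i,\tau^i\varphi$, $0\le i\le D$, take a minimal subfamily
$\psi_1,\dots,\psi_r$ that is linearly dependent for each fixed $y$. Then
$\det(\psi_\nu(\tau_i,y))\equiv0$. By minimality we can fix $\tau_2,\dots,\tau_r$ so
that the cofactors $c_\nu(y)$ of the first row do not all vanish identically. They are
rational, and $\sum c_\nu(y)\psi_\nu(\tau,y)=0$. Clearing denominators gives
$A\varphi=B$ with $(A,B)\ne(0,0)$, and so $A\ne0$.
\end{proof}

\section{Maps defined on a piece of a sphere}

\begin{Pro}\label{local}
Let $d,k\ge1$, $\alpha>k/2$ and $p'-q'<\binom{d+k}{k}$. Let $U$ be a ball centered on
$\HH$. Suppose $F:\overline\U\cap U\to M(p',q')$ is of class $C^\alpha$, is holomorphic
on $\U\cap U$, and satisfies $F^*F=I$ on $\HH\cap U$. Then the entries of $F$ are
rational, with degrees bounded in terms of $d$ and $p'$, and with denominators that do
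not vanish on $\overline\U$.
\end{Pro}

Fix a column $f$ of $F$ and an irrational $\gamma\in(0,1)$ with $k+\gamma\le2\alpha$.
Let $s$ range over $k+\gamma,k+2\gamma,\dots$; none of these is an integer. For
$a=(z_0,w_0)\in\HH\cap U$ put
\[
f_\beta(a;w)=\partial_z^\beta(f\circ a)(0,w)
=\big((\partial_z+2i\bar z_0\partial_w)^\beta f\big)(a(0,w)).
\]
We say that $f$ has \emph{order $s$} if there are a nonempty open set
$O\subset\HH\cap U$ and an integer $\ell>s/2$ such that
\[
\partial_w^\ell f_0(a;ih)=O(h^{s/2-\ell}).
\]
Here and below, estimates are uniform for $a\in O$ and small $h>0$, and we shrink $O$
freely. Subtracting a Taylor polynomial and using the Cauchy estimates shows that $f$
has order $k+\gamma$.

\begin{Lem}\label{derivs}
Suppose $f$ has order $s$. Then for all $\beta$ and $j$,
\begin{equation}\label{aniso}
\partial_w^jf_\beta(a;ih)=O\big(1+h^{(s-|\beta|-2j)/2}\big).
\end{equation}
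On a closed upper half-disc about $0$, and uniformly in $a$, the function
$f_0(a;\cdot)$ is $C^{s/2}$ and the functions $f_\beta(a;\cdot)$, $|\beta|\le k$, are
$C^{\gamma/2}$. For $1\le|\beta|\le k$, the vector $f_\beta(a):=f_\beta(a;0)$ is
continuous in $a$ and orthogonal to every column of $F(a)$.
\end{Lem}

\begin{proof}
On the set $|z|^2<h/4$, $|w-ih|<h/4$, the function $\rho$ is comparable to $h$. The
Cauchy estimates for $\partial_w^\ell(f\circ a)$ on this set give \eqref{aniso} for
$j\ge\ell$. Integration in $h$ gives it for smaller $j$, with no logarithms because
$s$ is not an integer. Since $f_\beta(a;t+ih)=f_\beta(a(0,t);ih)$, the H\"older
statements follow from the Hardy--Littlewood lemma. In particular
$f_\beta(a;ih)\to f_\beta(a)$ uniformly for $|\beta|\le k$.

Let $L_j=\partial_{z_j}+i\bar z_j\partial_t$ on $\HH$, and let $G$ be a column of $F$.
The function $a\mapsto G(a(0,ih))$ is annihilated by $\bar L_j$, and
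$L_jf_\beta(a;ih)=f_{\beta+e_j}(a;ih)$. Letting $h\to0$ we obtain
\[
\bar L_j\ip{G}{f_\beta}=\ip{G}{f_{\beta+e_j}},\qquad|\beta|<k,
\]
in the sense of distributions. As $\ip Gf$ is constant on $O$, the orthogonality
follows by induction.
\end{proof}

\begin{Lem}\label{tang}
Suppose $f$ has order $s$, and let $\ell>s+\gamma$. If $v_0$ is a column of $F(a)$ or
one of the vectors $f_\beta(a)$, $|\beta|\le k$, then
\[
\ip{\partial_w^\ell f_0(a;ih)}{v_0}=O(h^{(s+\gamma)/2-\ell}).
\]
\end{Lem}

\begin{proof}
We have $v_0=v(0)$, where $v(w)$ is a column of $F(a(0,w))$ or $f_\beta(a;w)$. The
function $v$ is holomorphic in an upper half-disc and $C^{\gamma/2}$ on its closure. By
Lemma \ref{derivs}, $\ip{f_0(a;t)}{v(t)}$ is constant for real $t$ near $0$. Write
$f_0(a;\cdot)=P+u$, where $P$ is a polynomial of degree less than $s/2$ and
$u(t)=O(|t|^{s/2})$. Then
\[
\text{const}=\ip{P(t)}{v(t)}+\ip{u(t)}{v_0}+\ip{u(t)}{v(t)-v_0}.
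\]
Apply to this identity the functional
\[
\varphi\mapsto\frac{\ell!}{2\pi i}\int_{-\varepsilon}^{\varepsilon}
\frac{\varphi(t)\,dt}{(t-ih)^{\ell+1}},\qquad\varepsilon\text{ small and fixed}.
\]
The constant and $\ip Pv$ extend holomorphically to the lower half-disc, so they
contribute $O(1)$. By Cauchy's formula in the upper half-disc, the second term
contributes $\ip{\partial_w^\ell f_0(a;ih)}{v_0}+O(1)$. The last term is
$O(|t|^{(s+\gamma)/2})$, so it contributes $O(h^{(s+\gamma)/2-\ell})$.
\end{proof}

\begin{Lem}\label{gain}
If $f$ has order $s$, then it has order $s+\gamma$.
\end{Lem}

\begin{proof}
Fix $\ell>s+\gamma$. List the $R=\binom{d+k}{k}$ multi-indices of length at most $k$
as $\beta_1=0,\beta_2,\dots,\beta_R$, with nondecreasing lengths.

Suppose first that $f_{\beta_1}(a),\dots,f_{\beta_R}(a)$ are independent for some
$a\in O$. Since $R-1\ge p'-q'$, Lemma \ref{derivs} shows that these vectors and the
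columns of $F$ span $\C^{p'}$ near $a$. Then Lemma \ref{tang} gives the conclusion.

Otherwise let $r\ge2$ be the least index with
$f_{\beta_1}\wedge\dots\wedge f_{\beta_r}\equiv0$ on $O$. Shrink $O$ so that
$|f_{\beta_1}\wedge\dots\wedge f_{\beta_{r-1}}|$ is bounded below. By boundary
uniqueness in the variable $w$,
\[
\bigwedge_{i\le r}(\partial_z+2i\bar z\,\partial_w)^{\beta_i}f=0
\]
on an open subset of $\U$. The left side is a polynomial in $\bar z$ with holomorphic
coefficients, so all these coefficients vanish. Hence, for every $\lambda\in\C^d$,
\[
v_1\wedge\dots\wedge v_r=0,\qquad
v_i(\lambda,w)=(\partial_z+\lambda\partial_w)^{\beta_i}(f\circ a)(0,w).
\]
Apply $\partial_\lambda^{\beta_r}\partial_w^{\ell-|\beta_r|}$ at $(\lambda,w)=(0,ih)$.
Give $\partial_\lambda$ weight $1$ and $\partial_w$ weight $2$, so that the total
weight is $J=2\ell-|\beta_r|$. Put $\sigma=s-|\beta_r|\ge\gamma$. By \eqref{aniso}, a
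derivative of $v_i$ of weight $\nu_i$ is $O(h^{-(\nu_i-\sigma)_+/2})$.

Consider a term of the Leibniz expansion in which at least two factors are
differentiated. Then
\[
\sum_i(\nu_i-\sigma)_+\le J-\sigma-\gamma=2\ell-s-\gamma .
\]
Indeed, the sum is $0$, at most $J-1-\sigma$, or at most $J-2\sigma$, according as
none, one, or several of the $\nu_i$ exceed $\sigma$.

If all derivatives fall on one factor $v_i$ with $i<r$, the term vanishes, because
$\beta_r\not\le\beta_i$. If they all fall on $v_r$, they produce
$\beta_r!\,\partial_w^\ell f_0$. Therefore
\[
f_{\beta_1}(a;ih)\wedge\dots\wedge f_{\beta_{r-1}}(a;ih)\wedge
\partial_w^\ell f_0(a;ih)=O(h^{(s+\gamma)/2-\ell}).
\]
This controls $\partial_w^\ell f_0$ modulo the span of the $f_{\beta_i}(a;ih)$, $i<r$.
These vectors converge uniformly to the independent vectors $f_{\beta_i}(a)$, and Lemma
\ref{tang} controls the inner products with the latter. Hence
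$\partial_w^\ell f_0(a;ih)=O(h^{(s+\gamma)/2-\ell})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
By Lemma \ref{gain}, $f$ has arbitrarily large order. By \eqref{aniso}, for each $l$
there is a boundary point near which $f$ is $C^l$ up to the boundary. Append zeros to
$f$ so that the target dimension exceeds $d+1$. Then apply Theorem \ref{Fo} and the
identity theorem.
\end{proof}

\section{Construction of a non-rational map}

\begin{Pro}\label{constr}
For $d\ge1$ and $k\ge2$ there are $N\le C_dk^d\log k$ and a $C^k$ map
$\phi:\overline\U\to\overline{\B^N}$, holomorphic in $\U$, such that:
\begin{enumerate}
\item $|\phi|=1$ on $\HH$;
\item the derivatives of order $l\le k$ are $O((1+|z|)^l)$;
\item $\phi(0,ih)\to0$ as $h\to\infty$.
\end{enumerate}
\end{Pro}

Put $m=16(k+d)$. Let $K$ be a large integer, which will depend only on $d$. We write
$X\lesssim Y$ or $X=O^*(Y)$ if $|X|\le C^mY$ with $C$ depending only on $d$, and in
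particular \emph{not on $K$}. Polynomial factors in $m$ are thus absorbed.
Multi-indices $\beta,\mu$ run over $|\beta|,|\mu|<2m$.

\subsection{Expansions on the complexified boundary}
The set $\Sigma=\{(x,y):\rho(x,y)=0\}$ is a complex manifold with coordinates
$(z,w,\zeta)$, since $\overline{w'}=w-2iz\cdot\zeta$ on it. Put
$\|x,y\|=\max(\|x\|,\|y\|)$ and
\begin{gather*}
\Sigma^0=\{(x,y)\in\Sigma:\|x,y\|<1\},\qquad \Sigma^+=\Sigma\cap(\U_1\times\U_1),\\
\Sigma_R=\{(ax,ay):a\in\HH,\ (x,y)\in\Sigma,\ \|x,y\|<R\}.
\end{gather*}
Then $\Sigma^0\subset\Sigma_1\subset\Sigma^+$ and $\Sigma_K=\delta_{\sqrt K}\Sigma_1$.
On $\U_1$ we have $|w+2i|\ge1+|z|^2$ and $|w+2i|\ge\omega/4$.

\begin{Lem}\label{taylor}
Let $\varphi$ be holomorphic on $\Sigma^0$, possibly vector valued, with
$|\varphi|\le\varepsilon$. There are holomorphic functions
$\varphi_\beta\lesssim\varepsilon$ on $\U_1$, depending linearly on the Taylor
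coefficients of $\varphi$, such that
\begin{equation}\label{tay}
\varphi(x,y)=\sum_\beta\varphi_\beta(x)\zeta^\beta+O^*(\varepsilon\|x,y\|^m)
\end{equation}
on $\Sigma^0$. On $\Sigma^+\setminus\Sigma^0$ the sum is $O^*(\varepsilon\|x,y\|^m)$,
so \eqref{tay} also holds at any such point where $\varphi$ is defined and
$|\varphi|\le\varepsilon$. If $\varphi$ depends only on $x$, then $\varphi_\beta=0$
for $\beta\ne0$.
\end{Lem}

\begin{proof}
Give $z,\zeta$ weight $1$ and $w$ weight $2$. Let $P=\sum P_\beta(x)\zeta^\beta$ be
the part of the Taylor series of weight less than $2m$. Since $\Sigma^0$ contains a
fixed polydisc, the coefficients of $P$ are $\lesssim\varepsilon$. The Schwarz lemma
for $\tau\mapsto(\varphi-P)(\tau z,\tau^2w,\tau\zeta)$ gives
$\varphi-P\lesssim\varepsilon\|x,y\|^m$ on $\Sigma^0$.

Let $u=w/(w+2i)$, so that $|u|<1$ on $\U_1$, and put
\[
\chi=(1-u)^m\sum_{l<m}\binom{m+l-1}{l}u^l .
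\]
Then $\chi\lesssim\omega^{-m}$. Also $1-\chi$ vanishes to order $m$ at $u=0$, so
$1-\chi\lesssim|u|^m\le|w|^m$. The functions $\varphi_\beta=\chi P_\beta$ have all the
stated properties.
\end{proof}

\subsection{Theta functions}

\begin{Lem}\label{theta}
Let $M=(4K^2m)^d$. There is an entire map $\Theta:\C^{d+1}\to\C^M$ with
$\Theta(z,w)=e^{imw}\Theta(z,0)$ and $\Theta\lesssim e^{-m\rho}$, having the following
two properties.
\begin{enumerate}
\item For $a\in\HH$ put
$\Theta^a_\beta=(2m)^{-|\beta|}\partial_z^\beta(\Theta\circ a)$. If $\|x\|\le1$ and
$y\in\U_1$, then $\Theta^a_\beta(x)\lesssim1$ and
\begin{equation}\label{dual}
\ip{\Theta^a_\beta(x)}{\Theta(ay)}=\zeta^\beta e^{-2m\rho(x,y)}+O^*(K^{-m}\omega(y)^m).
\end{equation}
\item There is a holomorphic function $Q\lesssim\omega^{-3m}$ on $\U_1$ with
\begin{equation}\label{repro}
\Theta(x)=\int_\HH Q(a^{-1}x)\Theta(a)\,da,\qquad x\in\U_1.
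\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
Let $\tau=1/(2Km)$. For $\xi\in\tau\mathbb Z^d$ put
\[
\vartheta_\xi(x)=(2\tau\sqrt{m/\pi})^{d/2}
\exp\big(imw+mz\cdot z-2m(z-\xi)\cdot(z-\xi)\big).
\]
The exponential has modulus $e^{-m\rho(x)-2m|\Re z-\xi|^2}$. The components of
$\Theta$ are the sums of the $\vartheta_\xi$ over the $M$ classes of
$\tau\mathbb Z^d$ modulo $2K\mathbb Z^d$. Poisson summation gives
\[
\sum_\xi\vartheta_\xi(x)\overline{\vartheta_\xi(y)}
=e^{-2m\rho(x,y)}\sum_{\nu\in\mathbb Z^d}
e^{-\pi^2K^2m|\nu|^2+2\pi iKm\,\nu\cdot(z+\zeta)}.
\]

Suppose $|z-z'|\le K$. The terms with $\nu\ne0$ in the last sum are at most
$e^{-3K^2m|\nu|^2}$ in modulus. If $\xi\ne\xi'$ lie in the same class, then
$|\Re z-\xi|^2+|\Re z'-\xi'|^2\ge K^2/2$. Such pairs therefore contribute at most
$Ce^{-mK^2/2}e^{-m\rho(x)-m\rho(y)}$ to $\ip{\Theta(x)}{\Theta(y)}$. Since
$2\Re\rho(x,y)\ge\rho(x)+\rho(y)$, we get
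\begin{equation}\label{kernel}
\ip{\Theta(x)}{\Theta(y)}-e^{-2m\rho(x,y)}\lesssim K^{-m}e^{-m\rho(x)-m\rho(y)},
\qquad|z-z'|\le K.
\end{equation}
Taking $x=y$ gives $\Theta\lesssim e^{-m\rho}$.

To prove (1), use the Cauchy estimates on a unit polydisc in $z$, noting that
$\beta!\le(2m)^{|\beta|}$. If $\omega(y)\le K$, apply them to \eqref{kernel} at
$(ax,ay)$. If $\omega(y)>K$, apply them to the trivial bound $O^*(1)$ for the left side
of \eqref{kernel}.

For (2), take $Q=c_0(w+2i)^{-3m}$. At $x=0$, integrate first in $t$ by residues and
then in $z$ by the mean value property. The integral equals $c_0I_0\Theta(0)$, where
\[
|I_0|=2\pi\frac{m^{3m-1}}{(3m-1)!}e^{-2m}\Big(\frac\pi{2m}\Big)^d.
\]
So $c_0=1/I_0\lesssim1$. The same computation applies to each $\Theta\circ b$,
$b\in\HH$. Hence \eqref{repro} holds on $\HH$, and therefore on $\U_1$.
\end{proof}

\subsection{The amplitudes}
Up to normalization, $\phi$ will be $\sum_jK^{-s_j}g_j\circ\delta_{K^{j/2}}$, with each
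$g_j$ close to a copy of $\Theta$. We choose the exponents $s_j$ so that, at each
stage, only $O(\log m)$ earlier terms have a significant effect on the derivatives.

Let $T=8m$ and $c=m/(32\log T)$. Let $\eta$ be the $T$-periodic function with
$\eta(x)=x\log(T/x)$ on $(0,T]$, and put
\[
s_i=\Big(\frac m{16}+\frac14\Big)i+c\,\eta(i).
\]
Since $\eta\ge0$ and $\eta(i+1)-\eta(i)\le\log T$,
\begin{equation}\label{incr}
s_i\ge mi/16,\qquad s_{i+1}-s_i\le m/8 .
\end{equation}
At \emph{stage} $j\ge1$ we use the following notation, for $0\le i<j$ and integers
$0\le l<2m$:
\[
A_i=K^{s_j-s_i},\qquad r_i=K^{-(j-i)/2},\qquad \sigma_l=\max_{i<j}A_ir_i^l .
\]
By \eqref{incr},
\begin{equation}\label{tail}
\sum_{i<j}A_ir_i^{2m}\le2K^{-7m/8}.
\end{equation}

Let $P$ be the largest multiple of $T$ with $P\le j-1$. Let $t(i)$ be the distance from
$i$ to $D_j=\{0,P,j-1\}$, and let $B=\lceil64\log T\rceil$. Call $i<j$ \emph{active}
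at stage $j$ if $t(i)<B$. There are at most $4B$ active indices. Since
$D_{j+1}\subset D_j\cup\{j\}$, an index $i<j$ that is active at stage $j+1$ is active
at stage $j$.

\begin{Lem}\label{ampl}
The maximum defining $\sigma_l$ is attained in $D_j$. Moreover
\[
\sum_{i\ \mathrm{inactive}}A_ir_i^l\lesssim K^{-m}\sigma_l,\qquad
\sum_{i<j}A_ir_i^l\lesssim\sigma_l .
\]
\end{Lem}

\begin{proof}
Up to a constant independent of $i$, $\log_K(A_ir_i^l)$ equals
$\psi(i)=\lambda i-c\eta(i)$, where $\lambda=l/2-m/16-1/4$. Note that
$|\lambda|\ge1/4$. Put $G(i)=\max_{D_j}\psi-\psi(i)$. By concavity,
\[
x\log(y/x)\ge\tfrac12\min(x,y-x),\qquad0\le x\le y .
\]

If $P\le i\le j-1$, compare $\psi$ with its chord over $[P,j-1]$. With $x=i-P$ and
$y=j-1-P$, this gives $G(i)\ge cx\log(y/x)\ge c\,t(i)/2$. In this case $t(i)\le4m$.

If $i\le P$, compare $\psi(i)$ with $\psi(0)$ when $\lambda<0$, and with $\psi(P)$ when
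$\lambda>0$. This gives $G(i)\ge t(i)/4+c\eta(i)$. When $t(i)\le4m=T/2$, we also have
$\eta(i)\ge t(i)/2$.

So $G\ge0$. As $cB/2\ge m$, every inactive $i$ has $G(i)\ge\max(m,t(i)/4)$. Each value
of $t$ is taken at most four times, and both sums follow.
\end{proof}

\subsection{The inductive step}
Write $\C^N$ as an orthogonal sum of $16B+1$ copies of $\C^M$, called \emph{blocks}. We
identify a block with its inclusion $\iota:\C^M\to\C^N$. We construct holomorphic maps
$g_i:\U_1\to\C^N$ and blocks $\iota_i$ with the following properties.
\begin{enumerate}
\item[(A)] $|g_i-\iota_i\Theta|\le K^{-m/4}$ on $\U_1$, and $g_i(0,ih)\to0$ as
$h\to\infty$. The values of $g_i$ lie in a sum of at most four blocks, including
$\iota_i$. We call these the blocks \emph{used by} $i$.
\item[(B)] $\iota_i$ is not used by any index that is active at stage $i$.
\item[(C)] For each $j$, with the notation of stage $j$, put
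\[
F_j=\sum_{i<j}A_i\,g_i\circ\delta_{r_i},\qquad
e_j(x,y)=\sum_{i<j}A_i^2-\ip{F_j(x)}{F_j(y)}.
\]
Then $|e_j|\le K^{-m/2}$ on $\Sigma_K$.
\end{enumerate}
Here $F_j$ is holomorphic on $\U_K$. For $j=0$ we have $F_0=0$ and $e_0=0$, and no
index is active.

Suppose that $g_0,\dots,g_{j-1}$ have been constructed and that (C) holds for $j$. At
most $16B$ blocks are used by active indices, so we can choose $\iota_j$ satisfying
(B). By (A), $g_i\lesssim1$ for $i<j$. By (B), distinct active indices $i$ have
distinct blocks $\iota_i$.

\begin{Lem}\label{orth}
For $a\in\HH$ there is a holomorphic map $V_a:\U_1\to M(N,M)$, continuous in $a$, such
that $V_a-\iota_j\lesssim K^{-m}$ and
\[
\ip{V_a(x)v}{F_j(ay)}\lesssim K^{-7m/8}\|x,y\|^m|v|,\qquad
(x,y)\in\Sigma^+,\ v\in\C^M.
\]
The range of $V_a-\iota_j$ lies in a sum of at most three blocks, which do not depend
on $a$.
\end{Lem}

\begin{proof}
For $j=0$ take $V_a=\iota_0$. Let $j\ge1$ and $a_i=\delta_{r_i}a$, so that
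$F_j(ay)=\sum A_ig_i(a_i\delta_{r_i}y)$. For a block $\iota$, apply Lemma \ref{taylor}
to $\overline{\iota^*g_i(a_iy)}$ and rescale. On $\Sigma^+$ we obtain
\begin{equation}\label{level}
\ip{\iota v}{A_ig_i(a_i\delta_{r_i}y)}
=\sum_\beta A_ir_i^{|\beta|}\,(G_{i\beta}(x)v)\,\zeta^\beta
+O^*(A_ir_i^{2m}\|x,y\|^m|v|),
\end{equation}
with holomorphic row vectors $G_{i\beta}\lesssim\sup|\iota^*g_i|$.

Take $\iota=\iota_j$. By (B) the active indices contribute nothing. Lemma \ref{ampl}
and \eqref{tail} give
\begin{equation}\label{fresh}
\ip{\iota_jv}{F_j(ay)}=\sum_\beta\sigma_{|\beta|}(H_\beta(x)v)\zeta^\beta
+O^*(K^{-7m/8}\|x,y\|^m|v|),
\end{equation}
with holomorphic $H_\beta\lesssim K^{-m}$.

We cancel the sum in \eqref{fresh} using the blocks $\iota_i$, $i\in D_j$. For each
$\mu$ choose $i=i(\mu)\in D_j$ with $A_ir_i^{|\mu|}=\sigma_{|\mu|}$. Lemma
\ref{taylor}, applied to $\Theta^{a_i}_\mu(x)$, gives a holomorphic
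$\widetilde\Theta_\mu\lesssim1$ on $\U_1$ with
$\widetilde\Theta_\mu-\Theta_\mu^{a_i}\lesssim\|x,y\|^m$ on $\Sigma^0$. Put
$b_\mu=\iota_i\widetilde\Theta_\mu\circ\delta_{r_i}$. We claim that on $\Sigma^+$
\begin{equation}\label{inv}
\ip{b_\mu(x)}{F_j(ay)}=\sum_\beta\sigma_{|\beta|}
\big(\delta_{\beta\mu}+E_{\beta\mu}(x)\big)\zeta^\beta+O^*(K^{-7m/8}\|x,y\|^m),
\end{equation}
with holomorphic $E_{\beta\mu}\lesssim K^{-m/4}$.

First consider the term of $F_j$ with index $i=i(\mu)$. By \eqref{dual} and (A),
\[
\varphi(x,y)=\ip{\Theta_\mu^{a_i}(x)}{\iota_i^*g_i(a_iy)}-\zeta^\mu\lesssim K^{-m/4}
\quad\text{on }\Sigma^0 .
\]
Lemma \ref{taylor} yields $\varphi_\beta\lesssim K^{-m/4}$ with
\[
\ip{\widetilde\Theta_\mu(x)}{\iota_i^*g_i(a_iy)}
=\zeta^\mu+\sum_\beta\varphi_\beta(x)\zeta^\beta+O^*(\|x,y\|^m)
\]
on $\Sigma^0$. This also holds on $\Sigma^+\setminus\Sigma^0$, where every term is
$O^*(\|x,y\|^m)$. Rescale by $\delta_{r_i}$ and multiply by $A_i$. The result has the
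form \eqref{inv}.

For the indices $i'\ne i$ use \eqref{level} with $\iota=\iota_i$. If $i'$ is active,
then $\iota_{i'}\neq\iota_i$, so $|\iota_i^*g_{i'}|\le K^{-m/4}$ by (A). Lemma
\ref{ampl} then bounds the contribution of all these indices, active or not, to
$E_{\beta\mu}$ by $O^*(K^{-m/4})$. With \eqref{tail}, this proves \eqref{inv}.

The matrix $E=(E_{\beta\mu})$ has size at most $(2m)^d$. So its norm is at most $1/2$
on $\U_1$ when $K$ is large. Let $H$ be the matrix with rows $H_\beta$, and set
\[
V_a(x)v=\iota_jv-\sum_\mu\big((I+E(x))^{-1}H(x)v\big)_\mu\,b_\mu(x).
\]
By \eqref{fresh} and \eqref{inv}, $V_a$ has the required properties.
\end{proof}

Next we compensate for the error $e_j$. Let $r=K^{-1/2}$. By (C), Lemma \ref{taylor}
applies to $e_j(a\delta_{1/r}x,a\delta_{1/r}y)$ and gives functions
$e_{a,\beta}\lesssim K^{-m/2}$. Define
\begin{gather*}
W_a(x)=\frac12\sum_\beta r^{|\beta|}e_{a,\beta}(\delta_rx)\,\Theta^a_\beta(0),\qquad
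\Theta'(x)=\int_\HH Q(a^{-1}x)W_a(a^{-1}x)\,da,\\
g_j(x)=\int_\HH Q(a^{-1}x)\,V_a(a^{-1}x)\big(\Theta(a)+W_a(a^{-1}x)\big)\,da .
\end{gather*}
These maps are holomorphic on $\U_1$. By \eqref{repro} and Lemma \ref{orth},
\begin{equation}\label{gj}
g_j=\iota_j(\Theta+\Theta')+O^*(K^{-m}),\qquad\Theta'\lesssim K^{-m/2}.
\end{equation}
The integrand defining $g_j$ is $O^*(\omega(a^{-1}x)^{-3m})$, so $g_j(0,ih)\to0$. Thus
(A) holds for $j$ when $K$ is large.

\begin{Lem}\label{error}
If $K$ is large, then \textup{(C)} holds for $j+1$.
\end{Lem}

\begin{proof}
Let $(x,y)\in\Sigma_1$. For $a\in\HH$ put $(x_a,y_a)=(a^{-1}x,a^{-1}y)\in\Sigma^+$ and
$\omega_a=\omega(x_a)$, and let $\zeta_a$ be the $\zeta$-coordinate of $(x_a,y_a)$. By
\eqref{omega}, $\omega(y_a)\le100\,\omega_a$. So Lemma \ref{orth} gives
\begin{equation}\label{cross}
\ip{g_j(x)}{F_j(y)}\lesssim K^{-7m/8}\int_\HH\omega_a^{-2m}da\lesssim K^{-7m/8}.
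\end{equation}

By \eqref{tay} and (C),
\[
\sum_\beta r^{|\beta|}e_{a,\beta}(\delta_rx_a)\zeta_a^\beta
=e_j(x,y)+O^*(K^{-m}\omega_a^m).
\]
By \eqref{dual} at $(0,y_a)$, used once for $\beta$ and once for the zero multi-index,
\[
\ip{\Theta_\beta^a(0)}{\Theta(y)}
=\zeta_a^\beta\ip{\Theta(a)}{\Theta(y)}+O^*(K^{-m}\omega_a^{2m}).
\]
Combining the two,
\[
\ip{W_a(x_a)}{\Theta(y)}
=\tfrac12e_j(x,y)\ip{\Theta(a)}{\Theta(y)}+O^*(K^{-m}\omega_a^{2m}).
\]
Multiply by $Q(x_a)$ and integrate, using \eqref{repro}. Since
$\ip{\Theta(x)}{\Theta(y)}=1+O^*(K^{-m})$ on $\Sigma_1$ by \eqref{kernel}, we find
\[
\ip{\Theta'(x)}{\Theta(y)}=\tfrac12e_j(x,y)+O^*(K^{-m}).
\]
As $e_j(y,x)=\overline{e_j(x,y)}$, it follows from \eqref{gj} that
\begin{equation}\label{square}
\ip{g_j(x)}{g_j(y)}=1+e_j(x,y)+O^*(K^{-m}).
\end{equation}

Finally, $F_{j+1}\circ\delta_{\sqrt K}=K^{s_{j+1}-s_j}(F_j+g_j)$. Hence
$e_{j+1}(\delta_{\sqrt K}x,\delta_{\sqrt K}y)$ equals $K^{2(s_{j+1}-s_j)}$ times
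\[
1+e_j(x,y)-\ip{g_j(x)}{g_j(y)}-\ip{g_j(x)}{F_j(y)}-\ip{F_j(x)}{g_j(y)} .
\]
By \eqref{incr}, \eqref{cross} and \eqref{square}, $e_{j+1}\lesssim K^{-5m/8}$ on
$\Sigma_K$. This is at most $K^{-m/2}$ for large $K$.
\end{proof}

No implied constant above depends on $j$, $m$ or $K$. So a single $K=K(d)$ works at
every stage, and the induction is complete.

\begin{proof}[Proof of Proposition \ref{constr}]
We have $N=(16B+1)(4K^2m)^d\le C_dk^d\log k$. Put
\[
\phi=\Big(\sum_{j\ge0}K^{-2s_j}\Big)^{-1/2}\sum_{j\ge0}K^{-s_j}\,
g_j\circ\delta_{K^{j/2}} .
\]
The maps $g_j\circ\delta_{K^{j/2}}$ are uniformly bounded on $\U_{K^{-j}}$. That set
contains the ball of radius $K^{-j}/(4+4|z|)$ about each $(z,w)\in\overline\U$. Since
$s_j\ge(k+1)j$, the Cauchy estimates show that $\phi$ is $C^k$ on $\overline\U$ and
satisfies (2). Property (3) follows from (A) and uniform convergence.

On $\HH$, condition (C) gives
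\[
\Big|\sum_{i<j}K^{-2s_i}-\Big|\sum_{i<j}K^{-s_i}g_i\circ\delta_{K^{i/2}}\Big|^2\Big|
\le K^{-2s_j},
\]
and (1) follows. Finally $|\phi|\le1$, by the Phragm\'en--Lindel\"of principle in the
variable $w$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to the Siegel realization, moving the given point slightly if necessary. The
Shilov boundary is parametrized by $(Y,X+iY^*Y)$ with $X$ Hermitian. Let
$\varphi(Y,X)$ be the boundary value of an entry of $f$.

Let $(Y_0,W_0)$ be a Shilov boundary point in $U$, with $X_0=\Re W_0$. For a unit row
vector $u\in M(1,q)$ put
\[
\Gamma(z,w)=(Y_0+zu,\;W_0+2iY_0^*zu+w\,u^*u),\qquad z\in\C^d .
\]
At $\Gamma(z,w)$ we have $\Im W-Y^*Y=\rho(z,w)\,u^*u$. Near $0$, the map
$f\circ\Gamma$ is therefore $C^\alpha$ on $\overline\U$ and sends $\HH$ into
$S_{p',q'}$. It is holomorphic in $\U$, being the uniform limit of
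$f\circ(\Gamma+(0,i\varepsilon I))$ as $\varepsilon\downarrow0$. So Proposition
\ref{local} applies to it. Restrict to the curves $(0,\tau)$ and
$(\tau\xi,i\tau^2|\xi|^2)$ in $\HH$, where $\tau$ is real. We see that $\varphi$ is
rational, of bounded degree, along the lines
\begin{equation}\label{lines}
(Y_0,\;X_0+\tau u^*u)\qquad\text{and}\qquad
\big(Y_0+\tau\xi u,\;X_0+\tau\Re(2iY_0^*\xi u)\big).
\end{equation}

The matrices $u^*u$ span the Hermitian matrices. So Lemma \ref{sep}, applied
repeatedly, shows that $\varphi$ is rational in $X$ for fixed $Y$. Now add the real
coordinates of $Y$ one at a time. Each is a coordinate $\tau$ in a direction $\xi u$,
and we write $Y=Y^0+\tau\xi u$. The polynomial change of variables
\[
X=X'+\tau\Re\big(2i(Y^0)^*\xi u\big)
\]
turns the lines of the second kind in \eqref{lines} into coordinate lines. It preserves
the slices on which $\tau$ and the coordinates not yet added are fixed. So Lemma
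\ref{sep} applies again. By induction, $\varphi$ is rational in $(Y,X)$.

Substituting $X=W-iY^*Y$, we obtain polynomials $A\neq0$ and $B$ such that the chosen
entry of $f$ satisfies
\[
A(Y,\bar Y,W)f(Y,W)=B(Y,\bar Y,W)
\]
on an open piece of the Shilov boundary. For fixed $Y$ both sides are holomorphic in
$W$. By boundary uniqueness on the half-planes
$\{X+iY^*Y+\tau\Lambda:\Im\tau>0\}$, with $\Lambda$ positive definite, the identity
holds on an open subset of the domain. Comparing the coefficients of the monomials in
$\bar Y$ shows that $f$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\phi$ be given by Proposition \ref{constr} with $d=p-q$. Let $\pi(Z)$ be the pair
formed by the first column of $Y$ and the entry $W_{11}$. By \eqref{cayley}, $\pi$ maps
$D_{p,q}$ into $\U$. Off $\{\Delta=0\}$, it maps $\overline{D_{p,q}}$ into
$\overline\U$ and $S_{p,q}$ into $\HH$. The map $\Delta\pi$ is polynomial. By the chain
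rule, the derivatives of $\phi\circ\pi$ of order $l\le k$ are $O(|\Delta|^{-3l})$. So,
with $L=3k+1$, the map $\Delta^L\,\phi\circ\pi$ is $C^k$ on $\overline{D_{p,q}}$.

By the Cauchy--Binet formula, the vector of $q\times q$ minors of $\binom IZ$ has
squared norm $\det(I+Z^*Z)$, and $\Delta$ is a linear combination of these minors.
After a unitary change and a scaling, we obtain $\varepsilon>0$ and a polynomial map
$b$, both depending only on $p$ and $q$, with
\[
|\varepsilon\Delta|^2+|b|^2=2^{-q}\det(I+Z^*Z).
\]
The right side is $1$ on $S_{p,q}$ and less than $1$ on $D_{p,q}$. As in the usual
tensor construction of proper maps \cite{D88}, put
\[
\Psi=\big((\varepsilon\Delta)^L\phi\circ\pi,\ (\varepsilon\Delta)^{L-1}b,\ \dots,\
\varepsilon\Delta\,b,\ b\big).
\]
Then $\Psi$ is $C^k$ on the closure, $|\Psi|=1$ on $S_{p,q}$, and $|\Psi|<1$ on
$D_{p,q}$. It has $O(k^d\log k)$ components, and zero components may be appended.

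If $\Psi$ were rational, restriction to $Y=0$, $W=wI$ would show that $\phi(0,w)$ is
rational. But $\phi(0,w)$ has norm $1$ on the real axis and tends to $0$ along the
imaginary axis, whereas a rational map of one variable has a single limit at infinity.
So $\Psi$ is not rational. The assertions about $f$ follow from
$\|Z\|\le\|f(Z)\|<1$ and the block form of $f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $d=p-q$. Since $\binom{d+k}{k}>k^d/d!$, Theorem \ref{main} applies with
$k=\lceil(d!\,c)^{1/d}\rceil$. This gives the upper bound. Theorem \ref{sharp} applies
with $N=c-d+1$ and $k=\lfloor\varepsilon(c/\log c)^{1/d}\rfloor$, for a small
$\varepsilon=\varepsilon(p,q)$. This gives the lower bound. For ball targets, use
$\Psi$ itself.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tube}]
Let $\varphi_1(t)=te^t/3$. Let $\varphi_2(t)$ be $t$ times an outer function, chosen so
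that $|\varphi_1|^2+|\varphi_2|^2=1$ on the unit circle. Since $1-|\varphi_1|^2$ is
positive and real analytic there, $\varphi_2$ is holomorphic near the closed disc.

Give $M(q,q)$ the Hilbert--Schmidt inner product, and write $X=X_0+\tau I$ with
$\operatorname{tr}X_0=0$. Define a linear map $f(Z):M(q,q)\to M(q,q)\oplus\C$ by
\[
f(Z)X=\big(ZX_0+\tau\varphi_1(\det Z)Z,\ \sqrt q\,\tau\varphi_2(\det Z)\big).
\]
For unitary $Z$ this is an isometry, and $f(0)=0$. So $\|f(Z)\|\le\|Z\|$, by the
maximum principle and the Schwarz lemma. Testing on $X=uv^*$ with unit vectors
$u\perp v$ gives the opposite inequality. Thus $f$ is proper and sends Shilov boundary
to Shilov boundary. The map $Z\mapsto f(Z)X$ is rational only if
$\operatorname{tr}X=0$. In particular, $f$ is not rational.

Suppose $f=\imath\circ(F_1\times F_2)$ as in (a), where $\Omega_2'$ may be a point.
Composing with automorphisms of the factors, which are rational, we may assume
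$F_1(0)=0$ and $F_2(0)=0$. Then $\imath$ fixes the origin, and so it is linear.
Matrices $A$ and $B$ coming from different factors have zero bisectional curvature. In
a domain of type one this curvature is a negative multiple of $|A^*B|^2+|AB^*|^2$.
Hence $f=f_1+f_2$, where $f_1\ne0$ is rational and
\[
f_2(Z')^*f_1(Z)=0,\qquad f_2(Z')f_1(Z)^*=0\qquad\text{for all }Z,Z'.
\]

Let $E$ be the span of the ranges of the $f_1(Z)^*$. For $X\in E$, the map $fX=f_1X$ is
rational, so $\operatorname{tr}X=0$. Therefore $I\perp E$, and so $fI=f_2I$. It follows
that for $X\in E$ and all $Z,Z'$,
\[
0=\ip{f(Z)X}{f(Z')I}=\overline{\varphi_1(\det Z')}\,\ip{ZX}{Z'} .
\]
This forces $X=0$. So $E=0$ and $f_1=0$, a contradiction.
\end{proof}

\end{document}
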